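\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\hyp}{\mathbf{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\al}{\alpha}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Multiplier ideals and the full Hodge filtration]{Multiplier ideals and the full Hodge filtration on nearby cycles}
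\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Multiplier ideals compute the first step of the Hodge filtration on the nearby cycles of a function. We show that every step is computed by conditions at divisorial valuations, once auxiliary functions are allowed. We also characterize all higher multiplier ideals by absolutely convergent integrals. For this, one auxiliary function is enough, and in general one is needed.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex variety of dimension $n$, and let $D$ be the divisor of a non-constant regular function $f$. Membership in the multiplier ideal $\JJ(\al D)$ can be tested by inequalities for divisorial valuations, or by the convergence of an integral, see \cite{La}. Budur \cite{Bu} showed that these tests compute the first step of the Hodge filtration on the nearby cycles of $f$. For $\al\in(0,1]$ and $0<\eps\ll1$,
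\begin{equation}\label{budur}
\frac{\JJ((\al-\eps)D)}{\JJ(\al D)}=F_1\psi_f^\al\OO_X .
\end{equation}
If $(X,D)$ is log canonical and $\al<1$, both sides vanish, and all the information lies in the later steps. In this note we give tests of the same two kinds for every step.

The question is local. We take $X$ affine with \'etale coordinates $x_1,\ldots,x_n$, and we identify quasi-coherent sheaves on $X$ with their global sections. Throughout, $p\ge0$ is an integer, $\al\ge0$ is rational, and $K=\CC(X)$. The direct image of $\OO_X$ by the graph embedding $i_f$ is
$$B_f=\bigoplus_{j\ge0}\OO_X\partial_t^j\delta\ \subset\ K[s]f^s,\qquad
\partial_t^j\delta=(-1)^js(s-1)\cdots(s-j+1)f^{s-j}.$$
The Hodge piece $F_{p+1}B_f$ consists of the elements of degree $\le p$ in $s$. Let $V$ be the filtration of Kashiwara and Malgrange, indexed so that $s+\al$ is nilpotent on $\Gr_V^\al$. For $\al\in(0,1]$ one has $\psi_f^\al\OO_X=\Gr_V^\al B_f$, with the induced filtration $F$.

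For a divisorial valuation $v$ over $X$ with log discrepancy $A(v)$, put
$$\JJ_v(\al D)=\{\,\phi\in K\mid v(\phi)+A(v)>\al\, v(f)\,\},$$
so that $\JJ(\al D)=\bigcap_v\JJ_v(\al D)$. By a \emph{family} we mean a sequence $\ba=(a_0,\ldots,a_m)$ of nonzero regular functions with $a_0=f$. Take variables $\bs=(s_0,\ldots,s_m)$ with $s_0=s$, and write $\ba^\bs=a_0^{s_0}\cdots a_m^{s_m}$. Let $\cR_p\subset\DD_X[\bs]$ be the operators of order $\le p$, where each $s_j$ is given order one. We intersect over all $v$ inside $K[\bs]\ba^\bs$, and then discard the new variables:
$$\JJ^{(p)}_\ba(\al D)=\Big(\bigcap_v\ \cR_p\cdot\JJ_v(\al D)\,\ba^\bs\Big)\Big|_{s_1=\cdots=s_m=0}\ \subset\ K[s]f^s .$$
This can only shrink when the family is enlarged. Put
$$\JJ^{(p)}(\al D)=\bigcap_\ba\JJ_\ba^{(p)}(\al D).$$
The definition involves no choices, and $\JJ^{(0)}(\al D)=\JJ(\al D)f^s$.

Let $U=\{a_0\cdots a_m\ne0\}$. A \emph{resolution} of $\ba$ is a projective morphism $\mu:Y\ra X$ from a smooth variety, which is an isomorphism over $U$, and such that $E=Y\setminus U$ is a simple normal crossing divisor. We call $\ba$ \emph{adapted} if, on some resolution, the forms $da_j/a_j$ generate $\Omega^1_Y(\log E)$.

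\begin{theoremA}
Every family can be enlarged to an adapted one. If $\ba$ is adapted, then for all $p$ and $\al$,
\begin{equation}\label{main}
\JJ^{(p)}(\al D)=\JJ_\ba^{(p)}(\al D)=F_{p+1}V^{>\al}B_f .
\end{equation}
In particular, for all $p$, all $\al\in(0,1]$, and $0<\eps\ll1$,
$$\frac{\JJ^{(p)}((\al-\eps)D)}{\JJ^{(p)}(\al D)}=F_{p+1}\psi_f^\al\OO_X .$$
\end{theoremA}

The case $p=0$ is (\ref{budur}). Letting $p$ vary, we recover $\psi_f^\al\OO_X$ as a filtered $\DD_X[s]$-module, and with it the monodromy weight filtration. Smoothness is not needed: we prove (\ref{main}) for the intersection complex of an arbitrary affine variety, see (\ref{right}).

On the graded pieces the differential operators disappear. The \emph{higher multiplier ideal} $\JJ_p(\al D)$ of \cite{Sa3}, \cite{SY} consists of the coefficients of $\partial_t^p\delta$ in the elements of $F_{p+1}V^{>\al}B_f$. Thus $\Gr^F_{p+1}\psi_f^\al\OO_X$ is the quotient $\JJ_p((\al-\eps)D)/\JJ_p(\al D)$. Given a family $\ba$ and a homogeneous polynomial $G\in K[\bs]$, define almost everywhere on $X$
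$$\|G\|(x)=\max\Big\{\,|G(x,\lam)|\ :\ \lam\in\CC^{m+1},\ \ |\lam|+\Big|\sum_j\lam_j\frac{da_j}{a_j}(x)\Big|\le1\Big\}.$$
Here we view a $1$-form as a vector in $\CC^n$ by means of the frame $dx_1,\ldots,dx_n$. Write $dx=dx_1\wedge\cdots\wedge dx_n$.

\begin{theoremB}
There is a nonzero regular function $h$ such that, for all $p$, all $\al$, and all $g\in\OO_X$, the following are equivalent.
\begin{enumerate}
\item[(i)] $g\in\JJ_p(\al D)$.
\item[(ii)] For one adapted family, or equivalently for every family, there is $G\in K[\bs]$, homogeneous of degree $p$, such that $G(1,0,\ldots,0)=g/f^p$ and $\|G\|^2/|f|^{2\al}$ is locally integrable on $X$.
\item[(iii)] There is a polynomial $G\in K[\lam]$ in one variable, of degree $\le p$, such that $G(0)=g/f^p$ and the form $G^2f^{-2\al}\,dx\wedge d\lam$ is locally square integrable on $W$. Here $W\subset X\times\CC\times\CC^n$ is the closure of the graph of $(x,\lam)\mapsto df/f+\lam\,dh/h$.
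\end{enumerate}
\end{theoremB}

By (iii), all higher multiplier ideals of $D$ are read off from the ordinary multiplier modules of $f$ on a single variety of dimension $n+1$. Neither theorem holds without auxiliary functions, see Example \ref{needed}. We do not know whether one function is also enough in Theorem A.

There are two immediate consequences. If $D$ is reduced and $\al>0$, then $I_p(\al D)f^{-p-\al}$, where $I_p(\al D)$ is the Hodge ideal, is the value of $F_{p+1}V^\al B_f$ at $s=-\al$ by \cite[Theorem A]{MP2}. So (\ref{main}) describes all Hodge ideals by valuations. Secondly, for $\al<1$ the minimal exponent $\widetilde\al_f$ exceeds $p+\al$ if and only if $1\in\JJ_p(\al D)$, by \cite[(1.3.8)]{Sa3}. So Theorem B makes $\widetilde\al_f$ a threshold of integrability, like the log canonical threshold $\min\{\widetilde\al_f,1\}$.

The case $p=0$ of (\ref{main}) is the theorem of Budur and Saito \cite{BS}. It has been extended to ideals in \cite{BMS}, to singular varieties in \cite{Di}, and to several functions in \cite{DY2}, each time for the lowest Hodge piece. For $p>0$, the birational formulas of \cite{MP1}, \cite{CM}, \cite{DY1} involve the derived direct image of a complex on a log resolution. The underived direct image gives only an inclusion, see \cite[Proposition 1.8]{DY1}. On the analytic side, the closest work is \cite{DLY}. It describes $\JJ_p(\al D)$, for $\al<1$ and $p+\al<\widetilde\al_f+1$, by the poles of the meromorphic continuation of $|g|^2|f|^{2s}$. It also describes $V$ by the poles of the continued pairings with all elements of $\OO_X[1/f][s]f^s$. Theorem B has no restriction on the range and uses no analytic continuation.

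Our starting point is the logarithmic complex used in \cite{MP1} and \cite{CM}. The new observation is that the extra variables turn its graded pieces into resolutions of vector bundles, while no sections are lost when these variables are set to zero. Modules generated by $\ba^\bs$ were studied in \cite{Sab}, and their Hodge theory is developed in \cite{DY2}. Adapted families are a local version of the sch\"on embeddings of \cite{Te}, and Lemma \ref{exist} follows an argument of \cite{LQ}. The varieties of critical points in Section 3 are modelled on those of \cite{Hu}.

\section{Proof of Theorem A}

We pass to right $\DD$-modules, for which the statement makes sense on singular varieties. We keep the decreasing indexing of $V$.

Let $Z\subset X$ be an irreducible closed subvariety of dimension $d$, not contained in $D$, with generic point $\eta$. Let $(M,F)$ be the filtered right $\DD_X$-module of the intersection complex of $Z$. Then $M\subset M_\eta$, and $F_{-d}M_\eta$ is the space $\omega_\eta$ of rational $d$-forms on $Z$. We require that no member of a family vanish identically on $Z$. The open set $U$, resolutions, and adapted families are now defined with $Z$ in place of $X$. A vector field $\xi$ acts on $M_\eta[\bs]\ba^\bs$ by
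$$(w\,\ba^\bs)\xi=\Big(w\xi-w\sum_js_j\,\xi(a_j)/a_j\Big)\ba^\bs .$$
If $v$ is the order along a prime divisor on a smooth model of $Z$, put
$$\omega_v=\{\,w\in\omega_\eta\mid \ord_v(w)+1>\al\,v(f)\,\}.$$
We will prove that, for $\ba$ adapted,
\begin{equation}\label{right}
\Big(\bigcap_v\ \omega_v\,\ba^\bs\cdot\cR_p\Big)\Big|_{s_1=\cdots=s_m=0}=F_{p-d}V^{>\al}(i_f)_*M
\end{equation}
inside $M_\eta[s]f^s$. For $Z=X$ we have $\omega_v=\JJ_v(\al D)\,dx$, and (\ref{right}) is the second equality in (\ref{main}). The first equality then follows from Lemma \ref{exist}, since $\JJ^{(p)}_\ba$ shrinks as $\ba$ grows.

Let $\ba$ be any family with a resolution $\mu:Y\ra Z$. We also regard $\mu$ as a map to $X$. Put
$$f'=f\circ\mu,\qquad T=\Omega^1_Y(\log E)^\vee,\qquad \LL=\omega_Y(-\lfloor\al\,\mu^*D\rfloor).$$
Let $N$ and $N'$ be the filtered $\DD$-modules of the extensions by zero of $\QQ_U^H[d]$ to $Y$ and to $X$. These extensions are mixed Hodge modules because $U$ is smooth and affine. We use the following facts from Saito's theory.

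\begin{enumerate}
\item[(S1)] The functor $F_qV^{>\al}(i_f)_*$ is exact on mixed Hodge modules, and it kills those supported on $D$. Indeed, $F_q(i_f)_*$ and all the $F_q\Gr_V^\beta(i_f)_*$ are exact, $F_q=F_qV^\beta$ for $\beta\ll0$, and $V^{>0}$ vanishes for a module supported on $t=0$. See \cite[3.1, 3.2, 5.1.14]{Sa1}.
\item[(S2)] The filtered direct image of $V^{>\al}(i_{f'})_*N$ satisfies
$$H^iF_q\,\mu_*\big(V^{>\al}(i_{f'})_*N,F\big)=F_qV^{>\al}(i_f)_*H^i\mu_*N.$$
See \cite[3.3.17]{Sa1} and \cite[2.14]{Sa2}.
\item[(S3)] The Spencer complex with terms $\omega_Y\otimes\bigwedge^jT\otimes F_{p-j}\DD_Y$ in degree $-j$ is a resolution of $F_{p-d}N$. See \cite[3.11]{Sa2}.
\item[(S4)] If $f'$ is a monomial in the coordinates of $Y$, then $V^{>\al}(i_{f'})_*\omega_Y$ is generated over $\DD_Y[s]$ by $\LL\otimes\delta$. See \cite[3.4, 3.5]{Sa2} and \cite[Section 4]{CM}.
\end{enumerate}

The sheaf $\LL[\bs]\ba^\bs$ is stable under the right action of $T$. So we can form the logarithmic Spencer complex $C$ with
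$$C^{-j}=\LL[\bs]\ba^\bs\otimes_{\OO_Y}\bigwedge\nolimits^jT\otimes_{\OO_Y}\mu^*\DD_X .$$
Its last differential is $w\otimes\theta\otimes P\mapsto w\theta\otimes P-w\otimes\theta P$. It is filtered by the subcomplexes $C_p$ with terms $\LL\ba^\bs\otimes\bigwedge^jT\otimes\mu^*\cR_{p-j}$. Up to sign, the associated graded complex $\Gr C$ is $\LL$ tensored with the Koszul complex of
\begin{equation}\label{sigma}
\sigma:T\ra\mu^*T_X\oplus\bigoplus_{j=0}^m\OO_Ys_j,\qquad
\sigma(\theta)=d\mu(\theta)+\sum_j\frac{\theta(a_j)}{a_j}s_j,
\end{equation}
over the symmetric algebra of the target.

The rule $w\otimes P\mapsto wP$ identifies the generic stalk of the sheaf $H^0C$ with $M_\eta[\bs]\ba^\bs$. Restriction to the generic point therefore gives a map
$$\rho:\hyp^0(Y,C_p)\ra M_\eta[\bs]\ba^\bs .$$
We obtain (\ref{right}) by computing the image of $\rho$ in Lemma \ref{val}, and its specialization at $s_1=\cdots=s_m=0$ in Lemma \ref{spec}.

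\begin{lemma}\label{exist}
Every family can be enlarged to an adapted one.
\end{lemma}

\begin{proof}
After adding a function, we may assume that $U$ is smooth. Choose a resolution which is a composition of blow-ups with centers over $Z\setminus U$. Since $Z$ is affine, there is a very ample divisor $A$ supported on $E$ such that $A+E_i$ is very ample for every component $E_i$ of $E$. From each of these linear systems choose at least $d+1$ general sections. For $A$, choose enough of them to define an immersion of $Y$. By Bertini's theorem, $E$ and the zero divisors of all these sections together form a simple normal crossing divisor $E'$.

We view the sections as regular functions $\phi$ on $U$. Let $y\in Y$. Each linear system has a chosen section not vanishing at $y$. Hence every component of $E'$ through $y$ has a local equation which is a ratio of two of the functions $\phi$. Let $\phi_0$ be a chosen section of $A$ not vanishing at $y$. As $\phi$ runs over the chosen sections of $A$, the forms
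$$d(\phi/\phi_0)=(\phi/\phi_0)(d\phi/\phi-d\phi_0/\phi_0)$$
generate $\Omega^1_Y$ at $y$. So the forms $d\phi/\phi$ generate $\Omega_Y^1(\log E')$. For $k\gg0$ the functions $(a_0\cdots a_m)^k\phi$ extend to $X$, and we add them to $\ba$.
\end{proof}

\begin{lemma}\label{val}
If the forms $da_j/a_j$ generate $\Omega^1_Y(\log E)$, then the image of $\rho$ is $\bigcap_v\omega_v\ba^\bs\cdot\cR_p$. In this intersection it is enough to take the prime divisors of $Y$.
\end{lemma}

\begin{proof}
By hypothesis $\sigma$ is injective on every fiber. So its cokernel $Q$ is locally free, and $\Gr_pC$ is a resolution of $\LL\otimes\Sym^pQ$. By induction on $p$, the complex $C_p$ is a resolution of a sheaf $\MM_p$, and there are exact sequences
$$0\ra\MM_{p-1}\ra\MM_p\ra\LL\otimes\Sym^pQ\ra0 .$$
The last term is torsion-free. Hence every stalk $\MM_{p,y}$ embeds in $\MM_{p,\eta}\subset M_\eta[\bs]\ba^\bs$, and
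\begin{equation}\label{strict}
\MM_{p,y}\cap\MM_{p-1,\eta}=\MM_{p-1,y}.
\end{equation}
Since $\MM_p$ is a quotient of $C^0_p$, we have $\MM_{p,y}=\LL_y\ba^\bs\cdot\cR_p$. The image of $\rho$ is $\bigcap_{y\in Y}\MM_{p,y}$.

If $v$ has center $y$ on $Y$, then $\LL_y\subset\omega_v$, because the fractional part of $\al\mu^*D$ is a klt boundary on $Y$. Equality holds when $y$ has codimension one. This shows that the image of $\rho$ lies in the intersection over all $v$.

For the converse, fix $y$, and suppose that $u\in\MM_{p,\eta}$ lies in $\MM_{p,z}$ for all codimension one points $z$ specializing to $y$. We show by induction on $p$ that $u\in\MM_{p,y}$. The image of $u$ in the vector bundle $\LL\otimes\Sym^pQ$ is regular at all such $z$, hence at $y$. Lift it to $u'\in\MM_{p,y}$. By (\ref{strict}), $u-u'$ lies in $\MM_{p-1,z}$ for all such $z$. By induction it lies in $\MM_{p-1,y}$.
\end{proof}

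Let $\overline C=C/(s_1,\ldots,s_m)C$, with the quotient filtration $\overline C_p$. In the next two lemmas the family need not be adapted.

\begin{lemma}\label{spec}
The groups $\hyp^i(Y,\overline C_p)$ and $\hyp^i(Y,C_p)$ vanish for $i\ne0$, and
$$\hyp^0(Y,\overline C_p)=F_{p-d}V^{>\al}(i_f)_*N'.$$
Setting $s_1=\cdots=s_m=0$ maps the image of $\rho$ onto $F_{p-d}V^{>\al}(i_f)_*M$.
\end{lemma}

\begin{proof}
Define a filtered complex $S$ in the same way as $\overline C$, with $\DD_Y$ in place of $\mu^*\DD_X$. By Lemma \ref{snc}, it is a resolution of $V^{>\al}(i_{f'})_*N$ by induced filtered $\DD_Y$-modules. So $\overline C=S\otimes_{\DD_Y}\mu^*\DD_X$ computes the filtered direct image in (S2). The direct image of $N$ is $N'$, placed in degree zero. This gives the assertions about $\overline C_p$.

Now filter $C_p$ by the powers of the ideal $(s_1,\ldots,s_m)$. This filtration is finite. Its $k$-th quotient is a direct sum of copies of $\overline C_{p-k}$, one for each monomial of degree $k$. Hence both $C_p$ and the kernel of $C_p\ra\overline C_p$ have hypercohomology only in degree zero. In particular $\hyp^0(Y,C_p)\ra\hyp^0(Y,\overline C_p)$ is surjective.

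Finally, the natural morphism of mixed Hodge modules $N'\ra M$ is surjective, and it is the identity at $\eta$. By (S1) it maps $F_{p-d}V^{>\al}(i_f)_*N'$ onto $F_{p-d}V^{>\al}(i_f)_*M$.
\end{proof}

\begin{lemma}\label{snc}
The complex $S_p$ is a resolution of $F_{p-d}V^{>\al}(i_{f'})_*N$.
\end{lemma}

\begin{proof}
By (S3), the inclusions $\LL\subset\omega_Y\subset N$ respect the action of $T$. They induce a filtered map $H^0S\ra(i_{f'})_*N$, and we may check the assertion \'etale locally. Where $f'$ is invertible, $V^{>\al}(i_{f'})_*N$ is $N\otimes\OO_Y[s]f'^s$, and the assertion follows from (S3).

Elsewhere we may assume that $Y=\CC^k\times\CC^{d-k}$, that $f'=y_1^{e_1}\cdots y_k^{e_k}$ with all $e_i>0$, and that $E$ is a union of coordinate hyperplanes. Then $S$ and $(i_{f'})_*N$, with their filtrations, are exterior products. The second factor is handled by (S3). So we may assume $k=d$, and by (S1) we may replace $N$ with $\omega_Y$.

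Now $\Gr S$ is the Koszul complex of the $d$ elements $y_i\xi_i+e_is$ of $\OO_Y[\xi_1,\ldots,\xi_d,s]$. Their zero set has dimension $d+1$ over $f'\ne0$, and dimension $d$ over $f'=0$. So they form a regular sequence, and the quotient ring has no $f'$-torsion. Therefore $S$ is a filtered resolution of $H^0S$. Moreover $\Gr H^0S\ra\Gr^F(i_{f'})_*\omega_Y$ is injective, because it is bijective where $f'\ne0$. Thus $H^0S\ra(i_{f'})_*\omega_Y$ is injective and strict. Its image is $V^{>\al}$ by (S4).
\end{proof}

\section{Proof of Theorem B}

Now $Z=X$. For any family with a resolution, the generic stalk of $H^0\Gr_pC$ consists of the elements $G\,dx$, with $G\in K[\bs]$ homogeneous of degree $p$. The map
$$\hyp^0(Y,C_p)\ra\Gamma_p:=\hyp^0(Y,\Gr_pC)$$
is given at the generic point by taking the part of degree $p$ in $\bs$. It is surjective since $\hyp^1(Y,C_{p-1})=0$. So the last assertion of Lemma \ref{spec} gives
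\begin{equation}\label{graded}
\JJ_p(\al D)=\{\,f^p\,G(1,0,\ldots,0)\mid G\,dx\text{ comes from }\Gamma_p\,\}.
\end{equation}
We compute $\Gamma_p$ for an adapted family in Lemma \ref{L2}, and for a suitable family $(f,h)$ in Lemma \ref{L4}. Together with (\ref{graded}), this gives (i)$\Leftrightarrow$(ii) for each adapted family, and (i)$\Leftrightarrow$(iii). To deduce (ii) from (i) for an arbitrary family, enlarge the family by Lemma \ref{exist}, and then set the added variables to zero. This does not increase $\|G\|$.

\begin{lemma}\label{L2}
If the forms $da_j/a_j$ generate $\Omega^1_Y(\log E)$, then $\Gamma_p$ consists of those $G\,dx$ for which $\|G\|^2/|f|^{2\al}$ is locally integrable on $X$.
\end{lemma}

\begin{proof}
We have $\Gamma_p=H^0(Y,\LL\otimes\Sym^pQ)$, with $Q$ as in Lemma \ref{val}. The dual $Q^\vee$ is a subbundle of $\mu^*\Omega_X^1\oplus\OO_Y^{m+1}$. By (\ref{sigma}), its fiber at a point of $U$ consists of the pairs $(-\sum_j\lam_j\,da_j/a_j,\,\lam)$. Hence $\|\cdot\|$ extends to a continuous norm on $\Sym^pQ$ over all of $Y$.

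Since $\mu$ is proper, the integrability condition says the following: in a local frame of $\Sym^pQ$, each coefficient $w$ of $G\,\mu^*dx$ is an $n$-form for which $|w|^2/|f'|^{2\al}$ is locally integrable. As $\mu^*D$ has normal crossings, this means that $w$ is a section of $\LL$.
\end{proof}

We now construct $h$. Take a log resolution $\mu:Y\ra X$ of $D$ obtained by blowing up centers over $D$, and write $\mu^*D=\sum e_iE_i$. There is a divisor $A=\sum c_iE_i$ such that $-A$ is very ample, all $c_i$ are positive, and the ratios $c_i/e_i$ are pairwise distinct. Indeed, some divisor supported on $\mu^*D$ is ample, ampleness is an open condition, and $\mu^*D$ is principal. Let $\Lambda\subset H^0(Y,\OO_Y(-A))\subset\OO_X$ be a finite-dimensional space defining an immersion of $Y$, and let $h\in\Lambda$ be general. Its divisor on $Y$ is $A+H$ with $H$ smooth, and $\mu$ is a resolution of the family $(f,h)$, with $E=\sum E_i+H$.

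On $Y\times\CC^n\times\CC^2$, with coordinates $\zeta$ and $(\lam_0,\lam_1)$ on the last two factors, consider the section
$$\tau=\sum_i\zeta_i\,\mu^*dx_i+\lam_0\frac{df}{f}+\lam_1\frac{dh}{h}$$
of the pull-back of $\Omega^1_Y(\log E)$. By (\ref{sigma}), $\Gr C$ is the direct image to $Y$ of the Koszul complex of $\tau$, tensored with $\LL$. Here $s_j$ acts as $\lam_j$. Let $\Sigma$ be the zero scheme of $\tau$ in the open set $(\lam_0,\lam_1)\ne(0,0)$.

\begin{lemma}\label{smooth}
The scheme $\Sigma$ is smooth of pure codimension $n$. The pull-back of $E$ to $\Sigma$ is a smooth reduced divisor, contained in $\{\lam_0\ne0\}$.
\end{lemma}

\begin{proof}
Taking residues of $\tau$, we see that $e_i\lam_0+c_i\lam_1=0$ at the points of $\Sigma$ over $E_i$, and $\lam_1=0$ at the points over $H$. So a point of $\Sigma$ lies over at most one component of $E$, and if it lies over one, then $\lam_0\ne0$.

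Over $U$, the scheme $\Sigma$ is a graph over $U\times(\CC^2\setminus0)$. Near a point over $H$, the function $f$ is invertible, $\mu$ is an isomorphism, and $h$ is part of a coordinate system. After an affine change of the fiber coordinates $\zeta$, the equations of $\Sigma$ there are $h\zeta_1+\lam_1=0$ and $\zeta_2=\cdots=\zeta_n=0$. This settles all points with $\lam_1=0$.

For $\lam_1\ne0$ we let $h$ vary. Regard $\tau$ as a section of $\Omega^1_Y(\log\sum E_i)$ on the open subset of $Y\times\CC^n\times\CC^2\times\Lambda$ where $\lam_1\neq0$ and $h$ generates $\OO_Y(-A)$ at the point $y\in Y$. At a zero of $\tau$, the point $y$ lies on at most one $E_i$. The derivative of $\tau$ in the direction $h'\in\Lambda$ is $\lam_1d(h'/h)$. Since $\Lambda$ defines an immersion, these derivatives span the elements of the fiber with zero residue. The derivative with respect to $\lam_0$ is $df/f$, which has residue $e_i\ne0$. So the zero scheme of $\tau$ has codimension $n$ and is smooth over $Y$. In particular it is smooth, and so is the preimage in it of each $E_i$. We conclude by generic smoothness of their projections to $\Lambda$.
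\end{proof}

\begin{lemma}\label{L4}
For the family $(f,h)$, the space $\Gamma_p$ consists of those $G\,dx$ for which $G(1,\lam)^2f^{-2\al}\,dx\wedge d\lam$ is locally square integrable on $W$.
\end{lemma}

\begin{proof}
Let $\Gamma=\bigoplus_p\Gamma_p$. We first show that $s_1,s_0$ is a regular sequence on $\Gamma$. By Lemma \ref{spec}, the only hypercohomology of $\Gr\overline C=\Gr C/s_1\Gr C$ is
$$\hyp^0(Y,\Gr\overline C)=\Gr^FV^{>\al}(i_f)_*N'.$$
So $s_1$ is injective on $\Gamma$, and $\Gamma/s_1\Gamma$ embeds in this module. By \cite[Corollary 1.2]{DY1}, for a mixed Hodge module on which $f$ acts bijectively, the operator $s+\al$ on $V^{>\al}$ is injective, and it is strict as a filtered map of degree one. By (S1), localizing $N'$ along $D$ does not change $(V^{>\al},F)$. Hence $s_0$ is injective on $\Gr^FV^{>\al}(i_f)_*N'$, as required.

It follows that $\Gamma$ is the kernel of $\Gamma_{s_0}\oplus\Gamma_{s_1}\ra\Gamma_{s_0s_1}$. By Lemma \ref{smooth}, the Koszul complex of $\tau$ is a resolution of $\OO_\Sigma$ away from $\lam_0=\lam_1=0$. Since localization commutes with cohomology, we get
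$$\Gamma=H^0(\Sigma,\LL).$$

Let $\Sigma_1=\Sigma\cap\{\lam_0=1\}$, and write $\lam=\lam_1$ on it. By homogeneity, $\Sigma\cap\{\lam_0\ne0\}=\Sigma_1\times\CC^*$. The rest of $\Sigma$ lies over $U$. Therefore $G\,dx\in\Gamma_p$ if and only if $G(1,\lam)\,dx$ is a section of $\LL$ on $\Sigma_1$.

By Lemma \ref{smooth}, $\Sigma_1$ is smooth and contains $U\times\CC$ as a dense open subset, and the divisor of $f$ on it has smooth support. The map $(y,\zeta,\lam)\mapsto(\mu(y),\lam,-\zeta)$ from $\Sigma_1$ to $W$ is proper and birational. So we may test integrability along the prime divisors $P$ of $\Sigma_1$.

The normal bundle of $\Sigma_1$ in $Y\times\CC^n\times\CC$ is $\Omega_Y^1(\log E)$. By adjunction, $\omega_{\Sigma_1}$ is the pull-back of $\omega_Y\otimes\omega_Y(E)$. Under this isomorphism $dx\wedge d\lam$ corresponds to $\pm\,\mu^*dx\otimes\mu^*dx$, as one sees over $U$. Let $r$ be the order along $P$ of $G(1,\lam)\,\mu^*dx$, as a section of the pull-back of $\omega_Y$. Then $G(1,\lam)^2dx\wedge d\lam$ has order $2r+1$ along $P$ if $P$ lies over $E$, and order $2r$ otherwise. In the first case integrability means $2r+2>2\al\ord_Pf$, and in the second it means $r\ge0$. In both cases the condition is $r\ge\lfloor\al\ord_Pf\rfloor$. Since $E$ pulls back to a reduced divisor, this says exactly that $G(1,\lam)\,dx$ is a section of $\LL$ along $P$.
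\end{proof}

\section{Examples}

\begin{example}\label{newton}
Let $f$ be a polynomial which is non-degenerate on the compact faces of its Newton polyhedron. Its singularity at $0$ need not be isolated. Write $f_i=\partial f/\partial x_i$ and $\mathfrak c=(f,x_1f_1,\ldots,x_nf_n)$. We claim that near $0$, for all $p$ and $\al$,
\begin{equation}\label{nondeg}
\JJ_p(\al D)=\sum_{j=0}^p\,(f_1,\ldots,f_n)^{p-j}\,\JJ(f^\al\mathfrak c^{\,j}).
\end{equation}

Take a smooth projective toric modification refining the normal fan. Over a neighborhood of $0$, the strict transform of $D$ is smooth and transverse to the toric boundary. So the family $(f,x_1,\ldots,x_n)$ is adapted there. Put $z_0=s_0/f$ and $z_i=s_0f_i/f+s_i/x_i$, and write $z=(z_1,\ldots,z_n)$. Since $s_i=x_iz_i-x_if_iz_0$, the norm on $\CC^{n+1}$ used to define $\|G\|$ is comparable to $|z|+|z_0||\mathfrak c|$, locally uniformly on $X$. Write $G=\sum_{|I|+j=p}g_Iz^Iz_0^j$. Then $\|G\|$ is comparable to $\sum|g_I||\mathfrak c|^{-j}$. So the integrability condition in (ii) means $g_I\in\JJ(f^\al\mathfrak c^{\,j})$ for all $I$. At $\bs=(1,0,\ldots,0)$ we have $z_0=1/f$ and $z_i=f_i/f$, which gives (\ref{nondeg}).

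For convenient isolated singularities, formulas of this kind are in \cite{Sa4} and \cite{Zh}.
\end{example}

\begin{example}\label{needed}
The family $\ba=(f)$ is not enough in Theorem A. Let $f=xy$ on $\CC^2$, with $\al=0$ and $p=1$. Every divisorial valuation satisfies $A(v)>\min\{v(x),v(y)\}$. So $\JJ_v(0)$ contains $x^{-1}$ or $y^{-1}$. Since
$$-\partial_t\delta=sf^{s-1}=\partial_x(y^{-1}f^s)=\partial_y(x^{-1}f^s),$$
we get $\partial_t\delta\in\JJ^{(1)}_{(f)}(0)$. But $\partial_t\delta\notin V^{>0}B_f$, because $\JJ_1(0)=(x,y)$ by (\ref{nondeg}).

The auxiliary variable cannot be removed from Theorem B either. Without it, $G$ is determined by $g$, and the integrability of a power of $|g|$ against a fixed weight defines an integrally closed ideal. For $f=x^3+y^3+z^3$, formula (\ref{nondeg}) gives
$$\JJ_1(\tfrac23D)=(x^2,y^2,z^2)+(x,y,z)^3 .$$
This ideal does not contain $xy$, so it is not integrally closed.
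\end{example}

\end{document}
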